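\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Spectral determination of the stadium]{Spectral determination of the Bunimovich stadium among simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Bunimovich stadium is determined by its Dirichlet eigenvalues among all simply connected planar domains with piecewise smooth boundary. The competing domain may have corners, and it need not be convex, symmetric, analytic or close to the stadium. It is enough that the $j$-th eigenvalues differ by $o(j^{-1/2})$.
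\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_1^2<\lambda_2^2\le\cdots$ be the Dirichlet eigenvalues of a bounded planar domain. The domain is \emph{spectrally determined} in a class if every member of the class with the same eigenvalues is congruent to it. Kac \cite{Kac} asked whether this always holds. Gordon, Webb and Wolpert \cite{GWW} found two simply connected polygons for which it fails. Very few positive examples are known when the shape of the competitor is unrestricted.

The eigenvalues see the billiard through the wave trace, whose singularities lie at lengths of closed trajectories \cite{AM}. Rigidity is therefore also studied for the set of these lengths, usually along deformations. De Simoi, Kaloshin and Wei \cite{DKW} proved such rigidity for symmetric domains near the disc, and asked for a version of the Guillemin--Kazhdan theorem \cite{GK} for hyperbolic billiards. The basic convex example of a hyperbolic billiard is the stadium \cite{Bu}. Shi \cite{Shi} recently showed that a long stadium has no infinitesimal length-isospectral deformation that fixes its flat sides and preserves its long axis of symmetry. Here we answer Kac's question for every stadium, in a class that contains the Gordon--Webb--Wolpert pair.

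\subsection{Main results}

Fix $a>0$, and let $\Omega_*$ be the stadium formed by the points at distance less than $1$ from a segment of length $a$. A \emph{curvilinear polygon} is a bounded connected open set whose boundary consists of finitely many disjoint Jordan curves. Each curve is made of finitely many arcs that are $C^\infty$ up to their ends and meet at interior angles in $(0,2\pi)$. A \emph{corner} is a vertex whose angle is not $\pi$.

\begin{theorem}[Spectral determination of the stadium]\label{thm:main}
For every $a>0$, a simply connected curvilinear polygon with the Dirichlet spectrum of $\Omega_*$ is congruent to $\Omega_*$.
\end{theorem}

Only the asymptotics of the spectrum are used, and holes can be allowed when corners are not. We prove the following stronger statement.

\begin{theorem}[Determination by high frequencies]\label{thm:asym}
Let $\Omega$ be a curvilinear polygon that is simply connected or has no corners. If
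\[
\lambda_j(\Omega)^2-\lambda_j(\Omega_*)^2=o(j^{-1/2})\qquad(j\to\infty),
\]
then $\Omega$ is congruent to $\Omega_*$.
\end{theorem}

These are results about the Laplace spectrum, and they do not settle the questions on the length spectrum posed in \cite{Shi}. Our proof also leaves open competitors that have both holes and corners, or rougher boundaries.

\begin{question}
Is $\Omega_*$ spectrally determined among all bounded planar domains?
\end{question}

\subsection{Related results}

The disc is determined by the isoperimetric inequality \cite{Kac}. Watanabe's ovals \cite{Wa} and the ellipses of small eccentricity treated by Hezari and Zelditch \cite{HZ} are determined among smooth domains. Both families are close to the disc. Other results restrict the competitor. Zelditch \cite{Ze} works within a generic class of analytic domains with a symmetry. Enciso and G\'omez-Serrano \cite{EG} determine regular polygons among convex piecewise smooth domains. Zhou \cite{Zh} detects analyticity among strictly convex domains. For stadia, the closest results are \cite{Shi} and the length spectral rigidity of piecewise analytic tables due to Chen, Kaloshin and Zhang \cite{CKZ}. Both concern deformations. We know of no earlier domain with ergodic billiard that is determined in a class as large as that of Theorem~\ref{thm:main}.

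Several ideas below have earlier sources. The contributions of the bouncing-ball orbits and of the curvature jumps to the spectrum of the stadium were computed in the physics literature \cite{SSCL,AG}. The double integral in Section~\ref{sec:trace} is the two-reflection term of Balian and Bloch \cite{BB}. Marvizi and Melrose \cite{MM} showed that certain degenerate orbits cannot cancel in the wave trace, whereas Koval and Vig \cite{KV} showed that cancellation to any finite order can occur. Shortest closed trajectories of convex tables are studied in \cite{Gh,BeBe}. Section~\ref{sec:prop} adapts the methods of Taylor \cite{Ta} and of Melrose and Sj\"ostrand \cite{MS} to jumps of curvature.

\subsection{Strategy and organization}

The heat trace shows that a competitor has no corners. It also gives the area, the perimeter and $\int\kappa^2$, where $\kappa$ is the curvature. The remaining information comes from the bouncing-ball orbits of $\Omega_*$, which have length $4$.

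In a convex table every closed trajectory has length at least four times the inradius \cite{Gh}, so a singularity at time $4$ limits the size of the table. A non-convex table can have a narrow neck next to a large room, and the position of the singularity gives no such bound. We use its amplitude instead. This requires control of all closed rays of length $4$ in an unknown table, including degenerate, grazing and gliding ones.

We first show that a shortest closed ray of length at most $4$ must run along a segment that is normal to the boundary at both ends and does not touch it elsewhere. The contribution of all these segments is the Fourier transform of one positive measure, and we prove that it cannot cancel. Hence there is no closed ray shorter than $4$. The amplitude at time $4$ then forces a part of the boundary of length at least $2a$ to consist of parallel walls. The value of $\int\kappa^2$ leaves the stadium as the only possibility.

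Section~\ref{sec:heat} treats the heat trace, and Section~\ref{sec:geom} the short closed rays. Section~\ref{sec:prop} proves propagation through the jumps of curvature. Section~\ref{sec:trace} computes the wave trace, and Section~\ref{sec:end} proves Theorem~\ref{thm:asym}.

\section{Heat invariants}\label{sec:heat}

A \emph{table} is a simply connected curvilinear polygon without corners. Its boundary is $C^{1,1}$, and we call its vertices \emph{junctions}. We write $A$ and $L$ for the area and perimeter, $X(s)$ for the counterclockwise arclength parametrization, and $\nu$ for the outer normal, so that $\nu'=\kappa X'$. Put $Z_\Omega(t)=\sum_j e^{-t\lambda_j^2}$.

\subsection{Smoothing the junctions}

Near a junction the boundary is the graph of a function $f_0$ with $f_0(0)=f_0'(0)=0$. Fix a cutoff $\chi$ equal to $1$ near $0$, and replace $f_0$ by $f(x)=(1-\chi(x/\delta))f_0(x)$ at each junction. This gives a smooth domain $\Omega_\delta$ with
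\begin{equation}\label{eq:f}
|f-f_0|\le C\delta^2,\qquad |f'-f_0'|\le C\delta,\qquad |f^{(k)}|\le C_k\delta^{2-k}\quad(k\ge2).
\end{equation}
Its curvature has bounded variation uniformly in $\delta$. The area and perimeter change by $O(\delta^3)$, and $\int\kappa^2$ changes by $O(\delta)$.

\begin{lemma}\label{lem:smooth}
For small $\delta$, $0<t\le1$ and $\Lambda\ge1$,
\begin{gather}
Z_{\Omega_\delta}(t)-Z_\Omega(t)=\frac{A(\Omega_\delta)-A(\Omega)}{4\pi t}+O(\delta^3t^{-1/2}),\label{eq:Zcomp}\\
\sum_{\lambda_j(\Omega)\le\Lambda}\bigl|\lambda_j(\Omega_\delta)^2-\lambda_j(\Omega)^2\bigr|\le C\delta^3\Lambda^4.\label{eq:evcomp}
\end{gather}
\end{lemma}

\begin{proof}
Interpolate linearly between $f_0$ and $f$. The intermediate domains are uniformly $C^{1,1}$, and the normal velocity $v$ satisfies $\int|v|\,ds\le C\delta^3$. By Hadamard's formula, at almost every value of the parameter the derivative of $\lambda_j^2$ is $-\int v|\partial_\nu u_j|^2\,ds$, for a suitable orthonormal eigenbasis $(u_j)$.

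If $p_t$ is the heat kernel and $X$ is a boundary point, then
\[
k_t(X):=\sum_j e^{-t\lambda_j^2}|\partial_\nu u_j(X)|^2=\lim_{y\downarrow0}y^{-2}p_t(X-y\nu,X-y\nu).
\]
So $k_t(X)$ is monotone under inclusion of domains tangent at $X$. Our domains lie between a disc and an annulus, of fixed sizes, tangent at $X$. For both models $k_t=(4\pi t^2)^{-1}(1+O(\sqrt t))$. The same therefore holds uniformly for our domains.

The derivative of $Z$ is $t\int vk_t\,ds$, which gives \eqref{eq:Zcomp}. The $j$-th eigenvalues of all the intermediate domains are uniformly comparable. Hence the left side of \eqref{eq:evcomp} is bounded by a constant times the parameter integral of $\int|v|k_{\Lambda^{-2}}\,ds$.
\end{proof}

\subsection{The first four coefficients}

\begin{proposition}\label{prop:heat}
For every table,
\[
Z_\Omega(t)=\frac{A}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac16+\frac{\sqrt t}{256\sqrt\pi}\int\kappa^2\,ds+o(\sqrt t).
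\]
\end{proposition}

\begin{proof}
For a smooth table the expansion begins with these four terms and continues with $t^{(k-1)/2}\int P_k\,ds$, $k\ge3$ \cite{SW,Gi}. Here $P_k$ is a universal polynomial of weight $k$ in the $\kappa^{(i)}$, and $\kappa^{(i)}$ has weight $i+1$. The construction is local, so its remainder estimates depend only on bounds for the derivatives of $\kappa$ and for the width of a collar.

Take $\delta=t^{3/8}$. The dilated domains $\delta^{-1}\Omega_\delta$ satisfy these bounds uniformly, and the dilated time is $t^{1/4}$. So the expansion holds for $\Omega_\delta$ with a remainder smaller than any given power of $t$, if enough terms are taken.

The linear term of $P_k$ integrates to zero. Every other monomial contains at most $k-2$ derivatives. It is $O(\delta^{2-k})$ on the modified arcs, which have length $O(\delta)$, and is bounded elsewhere. Thus each term with $k\ge3$ is $O(t^{(k-1)/2}\delta^{3-k})=O(t)$. Now apply \eqref{eq:Zcomp}, noting that $\delta^3t^{-1/2}=t^{5/8}$.
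\end{proof}

\begin{corollary}\label{cor:heat}
Under the hypotheses of Theorem~\ref{thm:asym}, $\Omega$ is a table, it contains a unit disc, and
\begin{equation}\label{eq:inv}
A=\pi+2a,\qquad L=2\pi+2a,\qquad \int\kappa\,ds=\int\kappa^2\,ds=2\pi.
\end{equation}
\end{corollary}

\begin{proof}
The hypothesis gives $Z_\Omega-Z_{\Omega_*}=o(\sqrt t)$. For a curvilinear polygon with angles $\theta_i$, Nursultanov, Rowlett and Sher \cite{NRS} prove that
\[
Z_\Omega(t)=\frac{A}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac1{12\pi}\int\kappa\,ds+\sum_i\frac{\pi^2-\theta_i^2}{24\pi\theta_i}+o(1).
\]
If there are $H$ holes, the Gauss--Bonnet formula turns the constant term into
\[
\frac{1-H}{6}+\sum_i\frac{(\pi-\theta_i)^2}{24\pi\theta_i}.
\]
This equals $1/6$, so the absence of holes is equivalent to the absence of corners. Hence $\Omega$ is a table, and Proposition~\ref{prop:heat} gives \eqref{eq:inv}.

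Bonnesen's inequality states that $rL\ge A+\pi r^2$ for a domain with inradius $r$ bounded by a rectifiable Jordan curve \cite{Os}. By \eqref{eq:inv} it reads $(r-1)(\pi r-\pi-2a)\le0$. Therefore $r\ge1$.
\end{proof}

\section{Short closed rays}\label{sec:geom}

From now on $\Omega$ is a table such that
\begin{equation}\label{eq:H}
\int\kappa^2\,ds\le2\pi\quad\text{and $\Omega$ contains the open unit disc about a point $p$.}
\end{equation}
This holds for the competitor and for $\Omega_*$.

\subsection{Rays and double normals}

Let $\cP$ be the compact space of pairs $(X,e)$ with $X\in\overline\Omega$ and $|e|=1$, where over a boundary point we identify $e$ with its mirror image in the tangent line. A point of $\cP$ is \emph{glancing} if $X\in\partial\Omega$ and $e$ is tangent there. A \emph{ray} is a continuous curve in $\cP$ that is an ordinary unit-speed billiard trajectory near each non-glancing point and satisfies $\dot X=e$ at glancing points. Rays may glide along any part of the boundary.

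For $s<s'<s+L$, let $D(s,s')$ be the length of the shortest path in $\overline\Omega$ from $X(s)$ to $X(s')$. We call this path the \emph{geodesic}. Let $\beta,\beta'\in[0,\pi]$ be the angles that it makes with the boundary arc $[s,s']$ at $X(s)$ and $X(s')$. We call them the \emph{angles of the arc}. We use the following standard properties of shortest paths in a $C^{1,1}$ Jordan domain (see \cite{BR}).
\begin{enumerate}
\item[(G1)] The geodesic is unique, is $C^1$, and depends continuously on its ends. It lies in the convex hull of any path in $\overline\Omega$ with the same ends.
\item[(G2)] The function $D$ is $C^1$, with $\partial_1D=-\cos\beta$ and $\partial_2D=\cos\beta'$. Both angles tend to $0$ with $s'-s$.
\item[(G3)] Geodesics from one point do not cross. Hence shortening an arc at one end does not increase its angle at the other end.
\end{enumerate}
A \emph{double normal} is a geodesic with $\beta=\beta'=\pi/2$. Double normals correspond to the critical points of $D$, and they form a nonempty compact set. Let $w>0$ be their least length. For $\Omega_*$ we have $w=2$, attained exactly by the chords perpendicular to the flat sides.

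\subsection{Shortest double normals}

A double normal could touch the boundary between its ends. We show that for a shortest one this would make $\int\kappa^2$ too large.

\begin{lemma}\label{lem:arc}
Suppose that an arc has one angle equal to $\pi/2$ and the other at most $\pi/2$, and that its ends are at distance $D=c<w$. Then the integral of $\kappa^2$ over the arc exceeds $\pi/c$.
\end{lemma}

\begin{proof}
Among the subarcs that satisfy the condition on the angles and have $D\le c$, choose a shortest one, say $[0,s_1]$. By symmetry we may assume $\beta=\pi/2$. Then $\beta'<\pi/2$ because $c<w$, and so $\partial_2D(0,s_1)>0$.

We claim that $D(0,s)\le c$ for $0<s\le s_1$. If $D(0,s)>c$, then $D(0,\cdot)$ attains its minimum over $[s,s_1]$ at an interior point $s_2$, with a value less than $c$. The arc $[0,s_2]$ has $\beta'=\pi/2$, and $\beta\le\pi/2$ by (G3). This contradicts minimality.

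Rescale so that $c=1$, and suppose that $\int_0^{s_1}\kappa^2\le\pi$. Let $\theta$ be the tangent angle, with $\theta(0)=0$. If $s_1\ge3/2$, let $\bar\theta$ be the mean of $\theta$ on $[0,3/2]$. Poincar\'e's inequality gives
\[
|X(\tfrac32)-X(0)|\ge\int_0^{3/2}\Bigl(1-\tfrac12(\theta-\bar\theta)^2\Bigr)\ge\frac32-\frac{9}{8\pi}>1,
\]
contrary to the claim. So $s_1<3/2$. Since $\int_0^s\theta^2\le(4s^2/\pi^2)\int_0^s\kappa^2$, we get for $s\le s_1$
\[
(X(s)-X(0))\cdot X'(0)\ge s-\frac{2s^2}{\pi}\ge\Bigl(1-\frac3\pi\Bigr)s.
\]
The arc thus lies in a cone about $X'(0)$ of half-angle less than $\pi/2$. By (G1) so does the geodesic, which contradicts $\beta=\pi/2$.
\end{proof}

\begin{lemma}\label{lem:clean}
If $w\le2$, every double normal of length $w$ is a segment that meets $\partial\Omega$ only at its ends.
\end{lemma}

\begin{proof}
Suppose that it joins $y$ to $y'$ and meets the boundary at an intermediate point $z$. It is tangent there. Name the ends so that the geodesic from $z$ to $y$ starts along the positive tangent. The geodesic from $z$ to $y'$ starts along the negative tangent, so by (G3) the arcs $[z,y]$ and $[y',z]$ do not overlap. Each has angles $0$ and $\pi/2$. The distances $c,c'$ between their ends add up to $w$. Lemma~\ref{lem:arc} gives
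\[
\int\kappa^2>\frac\pi c+\frac\pi{c'}\ge\frac{4\pi}{w}\ge2\pi,
\]
contrary to \eqref{eq:H}.
\end{proof}

\subsection{Closed rays of length at most four}

If the ends of an arc are at distance $D<2$, its geodesic avoids $p$. We then say that the arc \emph{encloses} $p$ if the loop formed by the arc and the geodesic has nonzero winding number about $p$. This winding number is locally constant on $\{D<2\}$, and it vanishes for short arcs.

\begin{lemma}\label{lem:cut}
Suppose that $[s_0,s_1]$ encloses $p$ and that both its angles are at most $\pi/2$. Then every subarc that encloses $p$, including $[s_0,s_1]$ itself, has $D\ge w$.
\end{lemma}

\begin{proof}
The enclosing subarcs with $D\le D(s_0,s_1)$ form a compact set. Let $[s,s']$ minimize $D$ on it. If $s>s_0$, then $\partial_1D(s,s')=0$. If $s=s_0$, then $\partial_1D\ge0$ by minimality, and $\partial_1D\le0$ by (G2) and (G3). In the same way $\partial_2D=0$. So the minimum is the length of a double normal.
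\end{proof}

\begin{proposition}\label{prop:rays}
A closed ray of length $\ell\le4$ satisfies $\ell\ge2w$. Equality holds only if the ray runs back and forth along a double normal of length $w$.
\end{proposition}

\begin{proof}
Let $Y$ be the set of boundary points on the ray. The ray lies in $\conv Y$, and $D\le\ell/2$ on $Y\times Y$. If equality holds for some pair, then both halves of the ray follow the geodesic between them. The ray reverses its direction at the two ends, so the geodesic is a double normal and we are done. We may thus assume $D<\ell/2\le2$ on $Y\times Y$, and we must show that $w<\ell/2$.

First, $p\notin\conv Y$. Otherwise $p$ lies in the convex hull of at most three points of $Y$. Their radial projections cut the unit circle about $p$ into arcs of lengths $\alpha_i\le\pi$, and $D<2$ excludes $\alpha_i=\pi$. The projection does not increase distances outside the disc, so
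\[
\ell\ge\sum_i2\sin(\alpha_i/2)>\frac2\pi\sum_i\alpha_i=4,
\]
a contradiction.

So $\arg(X-p)$ has a continuous branch on $\conv Y$. Subtract it from a continuous determination of $\arg(X(s)-p)$, $s\in\R$. On the closed set $\{s:X(s)\in Y\}$ the difference is continuous, takes values in $2\pi\mathbb Z$, and increases by $2\pi$ over a period. It must take different values at the ends of some complementary interval $(s_0,s_1)$. By (G1) the geodesic between these ends lies in $\conv Y$. Hence $[s_0,s_1]$ encloses $p$.

By the reflection law, in one of the two time directions the ray leaves $X(s_0)$ at an angle $\varphi\le\pi/2$ with the positive tangent. It leaves along a segment. This is clear if $\varphi>0$. If $\varphi=0$, it holds because the ray does not meet the open arc $(s_0,s_1)$. The segment ends at a point $X(s_2)$ with $s_1\le s_2<s_0+L$. By (G3), the angle of $[s_0,s_1]$ at $s_0$ is at most $\varphi$. The same argument applies at $s_1$. Lemma~\ref{lem:cut} now gives $w\le D(s_0,s_1)<\ell/2$.
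\end{proof}

\section{Propagation through the junctions}\label{sec:prop}

Smoothing at scale $\delta=o(\lambda^{-2/3})$ will not affect the wave trace at frequency $\lambda$ to the accuracy we need. Symbolic calculus, on the other hand, only requires $\delta$ to be larger than $\lambda^{-1}$ by a power of $\lambda$. In this section $h=1/\lambda\to0$ along a sequence, and $\delta\asymp h^{3/4}$. A quantity is \emph{negligible} if it is $O(h^\infty)$.

We consider families $u=u_h$ of solutions of the wave equation in $\R\times\Omega_\delta$. We assume that, for some fixed $N$, every $t$-derivative of $e^{i\lambda t}u$ is $O(h^{-N})$ in $L^2_{\rm loc}(\R;H^2)$. The semiclassical time frequency is then concentrated at $\tau=-1$.

\subsection{The wave front set}

Choose Cartesian coordinates centred at a point of $\partial\Omega$, with the first axis tangent, so that $\Omega_\delta$ is locally $\{X_2>f(X_1)\}$. Put $x=X_1$ and $y=X_2-f(X_1)$. The wave equation becomes
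\[
Pu=(V^2+W^2-T^2)u=0,\qquad T=-ih\partial_t,\quad W=-ih\partial_y,\quad V=-ih\partial_x-f'W.
\]

Let $S$ be the class of symbols $b(t,x,y,\tau,\xi)$ whose derivatives are $O(\delta^{-k})$, where $k$ counts the $x$-derivatives. The tangential operators $\Op(b)$ obey the usual calculus \cite[Chapter~4]{Zw}, with expansions in powers of $h/\delta\asymp h^{1/4}$. Call $b$ \emph{Lipschitz} if $b,\partial_xb\in S$. By \eqref{eq:f}, $f'$ is Lipschitz. For Lipschitz symbols, the errors in the leading-order product and adjoint formulas lie in $h\Op(S)$, and
\[
\tfrac ih[\Op(b),\Op(b')]-\Op(\{b,b'\})\in h^{1/4}\Op(S).
\]
Non-stationary phase applies to phases whose gradient is in $S$. In particular, the changes of variables $X\mapsto(x,y)$ and $x\mapsto s$ act on wave front sets through their $C^1$ limits.

We define a closed set $\WF(u)\subset\R\times\cP$. Over $\Omega$ it is the usual semiclassical wave front set, which propagates along straight lines. Over the centre of the chart, let $\xi_0$ be the tangential component of $e$. The point $(t_0,0,e)$ is not in $\WF(u)$ if $\Op(b)u$ is negligible in $L^2$ for some $h$-independent $b$ with $b(t_0,0,0,-1,\xi_0)\ne0$. By interpolation with the $H^2$ bound, $\partial_\nu u$ is then microlocally negligible there. Away from the junctions this is the usual boundary wave front set, which does not depend on the chart. At a junction we use only the chart centred there.

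Let $\Sigma$ be the wave front set of the Dirichlet data of $u$. Away from $\Sigma$, boundary terms in integrations by parts are negligible. Let $B=\Op(b)$ be microsupported away from $\Sigma$, with $b$ independent of $h$, and let $\widetilde B$ be microlocally the identity near $\supp b$. Put $\|u\|_1=\|u\|+\|Vu\|+\|Wu\|$. Below, $\mathrm{Err}$ stands for any term of size $O(h^{1/4})\|\widetilde Bu\|_1^2+O(h^\infty)$. The real part of $\langle Pu,B^*Bu\rangle=0$ gives
\begin{equation}\label{eq:ell}
\|VBu\|^2+\|WBu\|^2=\|TBu\|^2+\mathrm{Err}.
\end{equation}

Suppose that $|\xi|\ge1+\eps$ on $\supp b$, while $|\tau+1|$ and $|f'|$ are much smaller than $\eps$. Here $b$ may be independent of $\xi$ for large $|\xi|$. Since $-ih\partial_x=V+f'W$, identity \eqref{eq:ell} gives $\|Bu\|_1^2=\mathrm{Err}$. Iterating with nested cutoffs, we find that $Bu$ is negligible. So there is no wave front set in the elliptic region $|\xi|>1$, away from $\Sigma$.

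\subsection{Transversal points}

Near a point with $|\xi_0|<1$, the equation $(\xi-f'\eta)^2+\eta^2=\tau^2$ has two simple real roots $\eta_+>\eta_-$. They are Lipschitz symbols, and
\begin{equation}\label{eq:roots}
(1+f'^2)\eta_\pm-f'\xi=\pm\sqrt{(1+f'^2)\tau^2-\xi^2}.
\end{equation}
As in \cite{Ta}, we have microlocal factorizations
\[
P=(1+f'^2)(W-E'_\mp)(W-E_\pm)\quad\text{modulo negligible terms},
\]
where $E_\pm$ and $E'_\pm$ have symbols in $\eta_\pm+hS$ and do not depend on $y$. Indeed, the choice $E_\pm=\Op(\eta_\pm)$ leaves an error in $h\Op(S)$. Each error is removed by dividing its symbol by $(1+f'^2)(\eta_+-\eta_-)$, and each such step gains $h^{1/4}$.

The \emph{outgoing} and \emph{incoming} parts $u_\pm=(W-E_\mp)u$ satisfy $Wu_\pm=E'_\pm u_\pm$ microlocally, and they determine $u$ because $E_+-E_-$ is elliptic. The operators $E'_\pm$ are self-adjoint up to $O(h)$, and the Hamilton fields of $\eta_\pm$ are uniformly bounded. Apply the $L^2$ energy estimate in $y$ to cutoffs that shrink at a large fixed speed, and iterate. This shows that the tangential wave front sets of $u_\pm$ move at bounded speed as $y$ increases or decreases.

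\begin{lemma}\label{lem:hyp}
If a non-glancing boundary point lies in $\WF(u)\setminus\Sigma$, then a segment of the ray arriving at it lies in $\WF(u)$.
\end{lemma}

\begin{proof}
At $y=0$ we have $u_+=u_-$ microlocally. If $u_-$ were negligible there, both parts would be negligible in a collar, and so would $u$. Hence for each small height $y$ the wave front set of $u_-$ has a point within $Cy$ of the given point. It is an interior point of $\WF(u)$ with $\eta=\eta_-$. Follow it backwards along a straight line for a fixed short time, and let $y\to0$.
\end{proof}

The factorization holds on both sides of the boundary curve, and it has a second consequence. If one of the two parts of $u$ is negligible, so that the wave crosses the curve in the direction of $\pm\nu$ only, then $h\partial_\nu u=N_\pm u$ on the curve, microlocally. By \eqref{eq:roots}, the operators $N_\pm$ are elliptic and
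\begin{equation}\label{eq:DN}
N_++N_-\in h\Op(S).
\end{equation}

\subsection{Glancing points}

\begin{lemma}\label{lem:gl}
Let $(t_0,X_0,e)\in\WF(u)\setminus\Sigma$ be glancing. For all sufficiently small $r>0$, the set $\WF(u)$ contains a point $(t_0-r,X,e')$ with
\[
X=X_0-re+O(r^{3/2}),\qquad e'\cdot e=1-O(r).
\]
The implied constants depend only on $\Omega$.
\end{lemma}

\begin{proof}
Use the chart centred at $X_0$, oriented so that $\xi_0=1$. Put $\sigma=t_0-t$ and
\[
\phi=\sqrt{(x+\sigma)^2+y^2+(\xi-1)^2+r^3}-M\sqrt r\,\sigma,
\]
where $M$ is a large constant. The set
\[
K=\{\phi\le2r^{3/2},\ \sigma\le r,\ |\tau+1|\le r\}
\]
is compact, and on it the square root is at most $(M+2)r^{3/2}$. The given point has $\phi=r^{3/2}$. It suffices to show that $\WF(u)$ meets $K\cap\{\sigma=r\}$. Suppose that it does not.

For small $r$ and $h$ we have $|\xi-1|\le r$ and $|f'|\le Cr$ on $K$, where $C$ does not depend on $M$. Let $B$ be microsupported in $K$. By \eqref{eq:ell}, $\|WBu\|^2\le C\|Bu\|^2+\mathrm{Err}$. This gives the first of the following bounds, and a second use of \eqref{eq:ell} gives the other:
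\begin{equation}\label{eq:VW}
\begin{aligned}
\|(V-1)Bu\|^2+\|(T+1)Bu\|^2&\le Cr^2\|Bu\|^2+\mathrm{Err},\\
\|WBu\|^2&\le Cr\|Bu\|^2+\mathrm{Err}.
\end{aligned}
\end{equation}
Write $V,W,T$ also for the symbols of these operators. Half the Poisson bracket of $P$ with $\phi$ is
\[
Q=-M\sqrt r\,T+(V+T)\phi_x+(W-f'V)\phi_y+f''VW\phi_\xi .
\]
The derivatives $\phi_x,\phi_y,\phi_\xi$ are at most $1$ in absolute value, and $f''$ is bounded. Regard $Q$ as a quadratic form, with one factor $V$ moved across in the last term. Then \eqref{eq:VW} gives
\begin{equation}\label{eq:Q}
\operatorname{Re}\langle QBu,Bu\rangle\ge(M/2-C)\sqrt r\,\|Bu\|^2+\mathrm{Err}.
\end{equation}
Fix $M$ so that the coefficient is positive.

Let $\zeta(z)=e^{-1/z}$ for $z>0$ and $\zeta(z)=0$ otherwise, and take $c\in(\frac32r^{3/2},2r^{3/2})$. Let $\psi(\sigma,\tau)$ be a cutoff to $\{\sigma<r,\ |\tau+1|<r\}$ such that $u$ is microlocally negligible on $K\cap\supp(1-\psi)$. Put
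\[
G=\Op\bigl(\zeta(c-\phi)\psi\bigr),\qquad B=\Op\bigl(\sqrt{\zeta\zeta'}(c-\phi)\,\psi\bigr).
\]
Integrate by parts once in $h^{-1}\operatorname{Im}\langle Pu,G^*Gu\rangle=0$. Only the commutators of $G^*G$ with $V$, $W$ and $T$ remain, and the commutator formula yields $\operatorname{Re}\langle QBu,Bu\rangle=\mathrm{Err}$. By \eqref{eq:Q} and \eqref{eq:ell}, $\|Bu\|_1^2=\mathrm{Err}$.

Thus a microlocal bound $O(h^m)$ for $u$ near $K\cap\{\phi\le c\}$ improves to $O(h^{m+1/8})$ on $K\cap\{\phi<c\}$. Iterate along a decreasing sequence of values of $c$. The given point is then not in $\WF(u)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:prop}
Every point of $\WF(u)\setminus\Sigma$ is the end of a ray in $\WF(u)$ that can be continued backwards until it meets $\Sigma$. Moreover, every sequence of rays on a compact time interval has a subsequence that converges to a ray.
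\end{proposition}

\begin{proof}
Work on a compact time interval and away from $\Sigma$. At non-glancing points, move backwards in $\WF(u)$ by interior propagation and Lemma~\ref{lem:hyp}. At glancing points, jump by Lemma~\ref{lem:gl} with some step $r\le\eps$.

Let $\mathbf t$ be a Lipschitz vector field that extends the unit tangent. Along such a path, $X$ and $e\cdot\mathbf t(X)$ are uniformly Lipschitz in time. Hence the path has a limit in $\cP$ wherever reflections or jumps accumulate. Since $\WF(u)$ is closed, a maximal path covers the whole interval or approaches $\Sigma$.

As $\eps\to0$, a subsequence converges to a continuous curve in $\WF(u)$. Near a non-glancing point of the limit there are eventually no jumps, so the limit is an ordinary trajectory there. Near a glancing point $(X,e)$, all velocities and all difference quotients over jumps are close to $e$, so $\dot X=e$. The limit is therefore a ray.

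Along any ray, $e\cdot\mathbf t(X)$ equals $\pm1$ at glancing times and is uniformly Lipschitz between them. The same limiting argument therefore proves the last assertion.
\end{proof}

\section{The wave trace at the first length}\label{sec:trace}

\subsection{The statement}

Fix $0<\ell\le\min(2w,4)$. Let $\cN\subset\partial\Omega\times\partial\Omega$ be the set of ordered pairs of ends of double normals of length $\ell/2$. It is empty if $\ell<2w$. Let $F$ be the set of these ends. Put $d(s,s')=|X(s)-X(s')|$. By Lemma~\ref{lem:clean}, $D=d$ near $\cN$.

On $\cN$ we have $|\partial_s\partial_{s'}d|=1/d$. This gives H\"ormander's bound
\begin{equation}\label{eq:bil}
\Bigl|\iint e^{i\lambda d}\,b(X(s),X(s'))\,g(s)g'(s')\,ds\,ds'\Bigr|\le C\lambda^{-1/2}\|g\|_2\|g'\|_2
\end{equation}
for smooth $b$ supported near $\cN$. It holds on $\Omega$, and uniformly on $\Omega_\delta$. Indeed, the curvature has bounded variation, so in the $TT^*$ argument we may integrate by parts twice. The resulting kernel is $O((1+\lambda|s-s''|)^{-2})$, and Schur's test applies.

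Choose nonnegative test functions $\psi_1,\psi_2$, supported near $0$ and near $\ell$ respectively, with $\int\psi_1=1$ and $\psi_2=1$ near $\ell+\supp\psi_1$. We call $\supp\psi_2-\supp\psi_1$ the \emph{window}. Put
\[
\rho(t)=\int\psi_2(t+t')\psi_1(t')\,dt',\qquad
\Theta_\Omega(\lambda)=-2\sum_j\lambda_j\int e^{i\lambda t}\rho(t)\sin(\lambda_jt)\,dt .
\]

\begin{proposition}\label{prop:trace}
Let $U$ be a sufficiently small neighbourhood of $\cN$, and let the window be sufficiently small. There is a Lipschitz function $m\ge0$, supported in $U$, equal to $1$ on $\cN$, and smooth where neither variable is a junction, such that
\[
I(\lambda)=\iint m(s,s')\,e^{2i\lambda d(s,s')}\,ds\,ds'
\]
satisfies
\[
\int_\Lambda^{2\Lambda}\Bigl|\Theta_\Omega(\lambda)+\frac{\lambda^2}{2\pi}I(\lambda)\Bigr|\,d\lambda=o(\Lambda^2).
\]
If $\cN$ is empty, then $m=0$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:trace}}

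\emph{Step 1: smoothing.} The $j$-th term of $\Theta$ has $\lambda_j$-derivative $O\bigl(\lambda_j(1+|\lambda-\lambda_j|)^{-N}\bigr)$ for every $N$. So, for two tables whose $j$-th eigenvalues are within a factor $2$ for all large $j$, Weyl's law gives
\begin{equation}\label{eq:Tcomp}
\int_\Lambda^{2\Lambda}|\Theta_{\Omega'}-\Theta_\Omega|\,d\lambda\le C+C\sum_{\lambda_j(\Omega)\le8\Lambda}\bigl|\lambda_j(\Omega')^2-\lambda_j(\Omega)^2\bigr|.
\end{equation}
Take $\delta=\Lambda^{-3/4}$. By \eqref{eq:evcomp}, replacing $\Omega$ by $\Omega_\delta$ costs $O(\Lambda^{7/4})$. We work on $\Omega_\delta$ until the end of Step~4, with $h=1/\lambda$ and $\lambda\in[\Lambda,2\Lambda]$.

\emph{Step 2: localization.} For a function $g$ on the boundary, let $u$ solve the wave equation with Dirichlet data $e^{-i\lambda t}\psi_1(t)g$ and vanish for early times. Define
\[
Rg=\int e^{i\lambda t}\psi_2(t)\,\partial_\nu u(t)\,dt .
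\]
Expanding $u$ in eigenfunctions, with $\phi_j=\partial_\nu u_j$, gives
\[
R=-\sum_j\frac{\phi_j\otimes\phi_j}{\lambda_j}\int e^{i\lambda t}\rho(t)\sin(\lambda_jt)\,dt .
\]
Put $n=X\cdot\nu$. Rellich's identity $\int n\phi_j^2\,ds=2\lambda_j^2$ shows that $\Theta=\tr(nR)$.

Only the terms with $|\lambda_j-\lambda|\le\sqrt\lambda$ matter. Apply the elliptic estimate of Section~\ref{sec:prop} to $e^{-i\lambda_jt}u_j$. It shows that the boundary frequencies $|\xi|\ge2$ contribute negligibly to the trace.

Next let $B$ be a pseudodifferential cutoff on the boundary with compact microsupport. Let $B'$ be the identity near that microsupport. Suppose that no ray leads from the microsupport of $B$ to that of $B'$ in a time belonging to the window. Then $B'nRB$ is negligible in operator norm. Otherwise there would be unit vectors $g_h$ such that the solutions with data $e^{-i\lambda t}\psi_1Bg_h$ have wave front set over $\supp\psi_2$ and the microsupport of $B'$. These solutions satisfy the assumptions of Section~\ref{sec:prop} and vanish for early times, so Proposition~\ref{prop:prop} would produce such a ray. It follows that $\tr(nRB)$ is negligible.

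Let $B_0$ be the identity near $F\times\{\xi=0\}$ and microsupported close to this set. By Proposition~\ref{prop:rays}, no other boundary phase point lies on a closed ray of length $\ell$. By compactness of rays and a partition of unity, for a small enough window we obtain
\[
\Theta=\tr(nRB_0)+O(h^\infty).
\]

\emph{Step 3: two reflections.} Fix a pair in $\cN$ and short boundary arcs about its two points. Let $\cD,\cD'$ be the retarded double layer potentials on these arcs. At time frequency $\omega$ their kernel is $-\partial_{\nu'}G_\omega$, where
\[
G_\omega=\tfrac i4H_0^{(1)}(\omega d)=\frac{e^{i\pi/4+i\omega d}}{\sqrt{8\pi\omega d}}\bigl(1+O(\omega^{-1})\bigr)
\]
with a symbolic remainder.

Let $k$ be a density microlocalized near $\tau=-1$, $\xi=0$. By non-stationary phase, $\cD k$ moves away from the arc on both sides. Its normal derivative is continuous across the arc, and its inner and outer limits satisfy $v_i-v_e=k$. Thus $N_-v_i=N_+v_e$, and \eqref{eq:DN} gives $2v_i=(1+hJ)k$ with $J\in\Op(S)$. The same holds for $\cD'$, with an operator $J'$.

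Now take Dirichlet data $k=e^{-i\lambda t}\psi_1Bg$, with $B$ microsupported near the first point and $\xi=0$. Put
\[
v_1=2\cD(1+hJ)^{-1}k,\quad v_2=-2\cD'(1+hJ')^{-1}v_1,\quad v_3=-2\cD(1+hJ)^{-1}v_2,
\]
where each wave is restricted to the arc on which it arrives. The double normal is transversal at its ends and meets the boundary nowhere else. So $v_1+v_2+v_3$, cut off to a neighbourhood of it, solves the problem up to negligible errors until after the window. By the energy estimate it agrees with $u$ up to a negligible term. At times near $\ell$, on the first arc, \eqref{eq:DN} gives
\[
h\partial_\nu u=(N_+-N_-)v_2=2h\partial_\nu v_2+O(h)\|v_2\| .
\]
By \eqref{eq:bil}, the operators $\cD$, $\cD'$ and $h\partial_\nu\cD'$ from one arc to the other are uniformly bounded on $L^2$ at these frequencies. Hence $\partial_\nu u=-8\partial_\nu\cD'\cD k+O(1)\|k\|$.

Let $c(s,s')$ be the cosine of the angle at $X(s)$ between the chord to $X(s')$ and the inner normal. Let $\chi$ be a symmetric cutoff supported in $U$ and equal to $1$ near $\cN$. We choose $B_0$ after $\chi$, and the window last. Insert the asymptotics of $G_\omega$, and bound the lower-order terms by \eqref{eq:bil}. This gives
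\begin{equation}\label{eq:RR0}
\|(R-R^0)B_0\|\le C,
\end{equation}
where, with $d=d(s,s')$ and $d''=d(s'',s')$, the kernel of $R^0$ is
\[
-\frac{\lambda^2}{\pi}\int\chi(s,s')\chi(s'',s')\frac{c(s,s')c(s',s)c(s'',s')}{\sqrt{dd''}}\,\rho(d+d'')\,e^{i\lambda(d+d'')}\,ds'.
\]

\emph{Step 4: the trace.} Let $\Pi_\eps$ be a smooth Fourier multiplier on the boundary that equals $1$ near $\xi=0$ and is supported in $|\xi|\le\eps$. Its rank is $O(\eps\lambda)$, so \eqref{eq:RR0} gives
\[
\bigl|\tr\bigl(n(R-R^0)B_0\Pi_\eps\bigr)\bigr|\le C\eps\lambda
\]
with $C$ independent of $\eps$.

A ray that starts in the microsupport of $B_0$ makes two reflections by a time in the window. It can return to its initial phase point only if $\xi=0$. So $\tr(nRB_0(1-\Pi_\eps))$ is negligible, as in Step~2. For a small window, every critical point of $d$ in $\supp\chi$ with $2d\in\supp\rho$ lies over the set where $B_0$ is the identity. So $\tr(nR^0(1-B_0\Pi_\eps))$ is negligible, by non-stationary phase.

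Since $\eps$ is arbitrary, $\Theta=\tr(nR^0)+o(\lambda)$. Integrate the kernel over the diagonal and symmetrize in $s,s'$. The result is $\tr(nR^0)=-\lambda^2I(\lambda)/2\pi$, with
\[
m=\chi^2\rho(2d)\,c(s,s')c(s',s)\,\frac{n(s)c(s,s')+n(s')c(s',s)}{d}.
\]

Finally we replace $\Omega_\delta$ by $\Omega$ in this integral. By \eqref{eq:f}, the integrand changes by $O(\lambda\delta^2+\delta)$ on a set of area $O(\delta)$. This changes $\lambda^2I$ by $O(\lambda^{3/4})$. On $\cN$ we have $c=1$ and $n(s)+n(s')=d$. So $m=1$ there, and $m\ge0$ if $U$ is small. \qed

\section{Identification of the stadium}\label{sec:end}

Let $\Omega$ satisfy the hypotheses of Theorem~\ref{thm:asym}. By Corollary~\ref{cor:heat} it satisfies \eqref{eq:inv} and \eqref{eq:H}. Take $\ell=\min(2w,4)$, where $w$ refers to $\Omega$. Proposition~\ref{prop:trace} applies to $\Omega$ and to $\Omega_*$ with a common window. Let $I$ and $I_*$ be the resulting integrals. For these two domains the right side of \eqref{eq:Tcomp} is $o(\Lambda)$. Therefore
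\begin{equation}\label{eq:II}
\int_\Lambda^{2\Lambda}|I(\lambda)-I_*(\lambda)|\,d\lambda\longrightarrow0\qquad(\Lambda\to\infty).
\end{equation}

\subsection{Shortest double normals cannot cancel}

\begin{proposition}\label{prop:w}
We have $w\ge2$.
\end{proposition}

\begin{proof}
Suppose that $w<2$. Then $I_*=0$. Let $\mu$ be the image of the positive measure $m\,ds\,ds'$ under $2d-2w$. By \eqref{eq:II}, the integrals of $|\widehat\mu|$ over dyadic intervals tend to $0$. For $\zeta\in C_c^\infty(\R)$ we have
\[
\Bigl|\int\zeta(t/\eps)\,d\mu\Bigr|\le C\eps\int|\widehat\zeta(\eps\lambda)|\,|\widehat\mu(\lambda)|\,d\lambda .
\]
Summing over dyadic intervals gives, as $\eps\to0$,
\begin{equation}\label{eq:mu}
\mu([-\eps,\eps])=o\bigl(\eps\log\tfrac1\eps\bigr),\qquad
\int\zeta(t/\eps)\,d\mu=o(\eps)\quad\text{if }\int\zeta=0 .
\end{equation}

Let $z_0\in\cN$. The gradient of $d$ is Lipschitz and vanishes at $z_0$. So it is $O(r)$ on the circle of radius $r$ about $z_0$ in the $(s,s')$-plane. Suppose that every small circle contains a point where $d=w$. For $\sqrt\eps\le r\le r_0$, we then have $|2d-2w|\le\eps$ on an arc of length at least $c\eps/r$. Integration in $r$ gives $\mu([-\eps,\eps])\ge c\eps\log(1/\eps)$, contrary to \eqref{eq:mu}. Hence there are arbitrarily small circles about $z_0$ on which $d\ne w$.

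The double normal $z_0$ divides the boundary into two arcs, and one of them encloses $p$. So do its nearby subarcs. By Lemma~\ref{lem:cut}, $d\ge w$ in one quadrant near $z_0$. Therefore $d>w$ on the circles just found. The minimum of $d$ inside such a circle is a critical value, so it is at least $w$.

We have shown that $d\ge w$ on a neighbourhood of $\cN$. Repeat the construction with $U$ inside this neighbourhood. Now $\mu$ is supported in $[0,\infty)$. Also $\mu([0,\eps])\ge c\eps$, because $d-w=O(|z-z_0|^2)$. Choose $\zeta$ with integral zero that is nonnegative on $[0,\infty)$ and equals $1$ on $[0,1]$. Then $\int\zeta(t/\eps)\,d\mu\ge c\eps$, again contrary to \eqref{eq:mu}.
\end{proof}

\subsection{The amplitude at time four}

Now $\ell=4$. For $s\in F$, let $\iota(s)$ be the other end of the double normal, so that
\begin{equation}\label{eq:iota}
X(\iota(s))=X(s)-2\nu(s).
\end{equation}
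Put $\alpha=1-2\kappa$. Let $F_\pm$ be the set of $s\in F$ such that neither $s$ nor $\iota(s)$ is a junction, $\alpha(s)\alpha(\iota(s))=1$, and $\pm\alpha(s)>0$. The involution $\iota$ preserves both sets. Define
\[
M_\pm=\int_{F_\pm}|\alpha|^{1/2}\,ds .
\]

\begin{lemma}\label{lem:amp}
We have
\[
\lim_{\Lambda\to\infty}\frac1\Lambda\int_\Lambda^{2\Lambda}\lambda^{1/2}e^{-4i\lambda}I(\lambda)\,d\lambda=\sqrt{2\pi}\,\bigl(e^{i\pi/4}M_++e^{-i\pi/4}M_-\bigr).
\]
\end{lemma}

\begin{proof}
The amplitude $m$ is a finite sum of products of a smooth function of $X(s),X(s')$ with bounded functions of $s$ and of $s'$. By \eqref{eq:bil}, cutting off the $\eps$-neighbourhoods of the junctions in each variable changes $\lambda^{1/2}I$ by $O(\sqrt\eps)$. So it suffices to treat a smooth phase and amplitude, and then let $\eps\to0$.

At a point of $\cN$ the Hessian of $d$ has diagonal entries $\alpha(s)/2$ and $\alpha(s')/2$, and off-diagonal entries of absolute value $1/2$. Use a partition of unity. A piece with no critical point, or with a single nondegenerate one, contributes $O(\lambda^{-1})$ to $I$. Near a degenerate point of $\cN$ we have $\alpha(s)\alpha(s')=1$, so $\alpha(s')\ne0$. Stationary phase in $s'$ reduces such a piece to
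\[
\sqrt{2\pi/\lambda}\;e^{\pm i\pi/4}\int\bigl|2\partial_{s'}^2d\bigr|^{-1/2}\,m\,e^{2i\lambda g(s)}\,ds+O(\lambda^{-3/2}).
\]
Here $g(s)$ is the critical value, $\pm$ is the sign of $\alpha(s')$, and $m$ includes the cutoffs.

Averaging against $e^{-4i\lambda}$ restricts the integral to $\{g=2\}$, by dominated convergence. At almost every point of this set $g'=g''=0$. So it agrees, up to a null set, with the corresponding part of $F_\pm$. There $|2\partial_{s'}^2d|^{-1/2}=|\alpha(s)|^{1/2}$. Summing the pieces proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
For $\Omega_*$, the set $F_+$ consists of the two open flat sides and $F_-$ is empty. The numbers $e^{\pm i\pi/4}$ are linearly independent over $\R$. Hence \eqref{eq:II} and Lemma~\ref{lem:amp} give $M_+=2a$ for $\Omega$.

The Lipschitz map $X-2\nu$ has derivative $\alpha X'$. By \eqref{eq:iota}, it maps $F_+$ bijectively onto itself. The area formula gives $|F_+|=\int_{F_+}\alpha\,ds$. Consequently
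\[
\int_{F_+}\kappa\,ds=0,\qquad 2a=\int_{F_+}\alpha^{1/2}\,ds\le|F_+|,
\]
the second relation by the Cauchy--Schwarz inequality. Using \eqref{eq:inv}, we obtain
\[
\int_{F_+}\kappa^2\,ds+\int_{\partial\Omega\setminus F_+}(\kappa-1)^2\,ds=2\pi-4\pi+L-|F_+|=2a-|F_+|\le0 .
\]
So $\kappa=0$ almost everywhere on a set of length $2a$, and $\kappa=1$ almost everywhere else.

It follows that $\Omega$ is convex, and that it is the $1$-neighbourhood of a compact convex set $K$ of perimeter $2a$. Steiner's formula gives $A=|K|+2a+\pi$, so $|K|=0$ by \eqref{eq:inv}. Thus $K$ is a segment of length $a$, and $\Omega$ is congruent to $\Omega_*$.
\end{proof}

Theorem~\ref{thm:main} is a special case of Theorem~\ref{thm:asym}.

\end{document}
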